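\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\rr}{\mathbb R}
\newcommand{\pp}{\mathbb P}
\newcommand{\ev}{\mathbb E}
\newcommand{\HH}{\mathbb H}
\newcommand{\LL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathbf i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\len}{\operatorname{len}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title{General $\beta$ KPZ fixed points via Jack polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $\beta\ge2$ we construct a growth process in continuous space and time which is invariant under the $1{:}2{:}3$ KPZ scaling and has Tracy--Widom $\beta$ fluctuations. It consists of infinitely many ordered interfaces. For $\beta>3$ we prove that these are KPZ fixed points, driven by independent directed landscapes and coupled by an inverse square potential of strength $\beta(\beta-2)/4$. This gives a last passage formula for the Tracy--Widom $\beta$ law. The construction uses subsequential edge limits, taken jointly in space and time, of a multilevel dynamics based on Jack polynomials. For $\beta=2$ the full limit exists and is an explicit hierarchy of KPZ fixed points, each reflected off the previous one.
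\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Preface}
The Airy$_\beta$ point process $A^\beta_1>A^\beta_2>\cdots$ is formed by the negatives of the Dirichlet eigenvalues of the operator $-\partial_y^2+y+2\beta^{-1/2}B'(y)$ on the half-line, where $B'$ is white noise. It describes the largest particles of the Hermite $\beta$ ensemble, and the law of $A_1^\beta$ is the Tracy--Widom $\beta$ distribution \cite{RRV}.

For $\beta=2$ the same law governs random growth in one dimension. The universal model of such growth is the \emph{KPZ fixed point} \cite{MQR}. By \cite{NQR} it can be written as
\begin{equation}\label{eq_KPZ}
h(y,t)=\max_{x\in\rr}\{h(x,s)+\LL(x,s;y,t)\},
\end{equation}
where $\LL$ is the \emph{directed landscape} of \cite{DOV}. Under the narrow wedge initial condition, $h(0,1)$ has the law of $A^2_1$. Other geometries lead to $\beta=1$ and $\beta=4$.

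One link between random matrices and growth is Warren's process of interlacing reflected Brownian motions \cite{W}. Each of its levels is a Dyson Brownian motion, and its rightmost particles form a last passage percolation. Gorin and Shkolnikov \cite{GS} extended this process to general $\beta$, starting from multilevel Markov chains built out of Jack polynomials. They proposed to look for the Tracy--Widom $\beta$ law at the edge of these chains or of simpler versions of them.

Much has been learned since. The multilevel diffusion is now understood for all $\beta\ge2$ \cite{BS}. Guionnet and Huang \cite{GH} found the Airy$_\beta$ point process in discrete $\beta$ ensembles and in the Jack--Plancherel measure. The Airy$_\beta$ line ensemble was constructed in \cite{GXZ}, \cite{HZ}, and edge limits of Jack processes were obtained in \cite{X}, \cite{HXX}. These edge results concern one point or one space-like curve, where exact formulas exist. In the language of \eqref{eq_KPZ}, they describe a single value of $t$.

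The aim of this article is to describe the evolution in $t$, that is, to find what replaces \eqref{eq_KPZ} for general $\beta$. It turns out that no new noise is needed. One takes independent copies of the \emph{ordinary} directed landscape, and $\beta$ enters only as a coupling constant between them.

\subsection{Our results}
Fix $\beta\ge2$ and set
\[
\theta=\beta/2,\qquad \kappa=\theta(\theta-1)=\beta(\beta-2)/4.
\]
For a Young diagram $\lambda$ put $\ell_i=\lambda_i-\theta i$, and let $\lambda+e_i$ be the result of adding a box to row $i$. Define
\begin{equation}\label{eq_U}
U_i(\lambda)=\prod_{j\ne i}\left(1-\frac{\kappa}{(\ell_i-\ell_j)(\ell_i-\ell_j+1)}\right)
\end{equation}
if $\lambda+e_i$ is a Young diagram, and $U_i(\lambda)=0$ otherwise. Then $0\le U_i\le1$.

Let $\Pi_1,\Pi_2,\dots$ be independent Poisson processes of unit intensity in $\rr^2$, whose points carry independent uniform marks in $[0,1]$. A \emph{chain} is a set of points which is totally ordered in the coordinatewise order.

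\begin{definition}\label{def_model}
The \emph{Jack growth model} is the following field of Young diagrams $\lambda(p)$, $p\in\rr_{\ge0}^2$. The row $\lambda_i(p)$ is the size of a longest chain of accepted points of $\Pi_i$ in the rectangle $[0,p]$. A point $p\in\Pi_i$ is accepted if its mark is less than $U_i(\lambda(p-))$, where $\lambda(p-)$ is computed from the accepted points in $[0,p]\setminus\{p\}$.
\end{definition}

We will see that this is the multilevel dynamics of \cite{GS} with a Plancherel specialization in the level direction as well as in the time direction. For $\theta=1$ it is the Gates--Westcott model \cite{GW}, \cite{PS}.

For a large real $N$ we identify a point $q=(x,t)$ with the point
\begin{equation}\label{eq_coords}
(a,b)=(Nt+N^{2/3}x,\;Nt-N^{2/3}x).
\end{equation}
Let $d_i(p;q)$ be the size of a longest chain of $\Pi_i$, accepted or not, in the rectangle $(p,q]$. It is $-\infty$ unless $p\le q$. For $p=(x,s)$ and $q=(y,t)$ put
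\[
h_i^N(q)=\frac{\ell_i(q)-2Nt}{N^{1/3}},\qquad
\LL_i^N(p;q)=\frac{d_i(p;q)-2N(t-s)}{N^{1/3}}.
\]
Convergence is understood as locally uniform convergence for each $i$, on $\HH=\rr\times(0,\infty)$ for $h_i^N$ and on $\{s<t\}$ for $\LL_i^N$.

\begin{theorem}\label{thm_tight}
Let $\beta\ge2$. Every sequence $N\to\infty$ has a subsequence along which $(h_i^N,\LL_i^N)_{i\ge1}$ converges in law. Each limit point $(h_i,\LL_i)_{i\ge1}$ has the following properties.
\begin{enumerate}[(a)]
\item The $\LL_i$ are independent directed landscapes. Their restrictions to times after $t$ are independent of the whole system up to time $t$.
\item The functions $h_1\ge h_2\ge\cdots$ are locally H\"older continuous on $\HH$, with any exponent below $1/2$ in space and below $1/3$ in time.
\item For each $(x,t)\in\HH$ the sequence $\theta^{-2/3}t^{-1/3}\bigl(h_i(x,t)+x^2/t\bigr)$, $i\ge1$, is the Airy$_\beta$ point process.
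\end{enumerate}
\end{theorem}

A \emph{path} is a continuous real function $\gamma$ on a closed time interval. We write $\gamma_r=(\gamma(r),r)$. As in \cite{DOV}, the length of $\gamma$ in the landscape $\LL_i$ is
\[
\len_i(\gamma;s,t)=\inf_{s=t_0<\dots<t_n=t}\ \sum_{k=1}^n\LL_i(\gamma_{t_{k-1}};\gamma_{t_k})\in[-\infty,\infty).
\]
We also set
\[
V_i=\sum_{j\ne i}\frac1{(h_i-h_j)^2},\qquad
\mathcal C_i=\{q\in\HH:h_i(q)=h_{i+1}(q)\},\qquad\mathcal C_0=\emptyset.
\]
At time zero every $h_i$ is taken to be the narrow wedge: it equals $0$ at $o=(0,0)$ and $-\infty$ elsewhere. Our main result is the following.

\begin{theorem}\label{thm_main}
Let $\beta>3$. For every limit point in Theorem \ref{thm_tight}, almost surely, for all $i\ge1$, $y\in\rr$ and $0\le s<t$,
\begin{equation}\label{eq_main}
h_i(y,t)=\max_{\gamma:\,\gamma(t)=y}\left\{h_i(\gamma_s)+\len_i(\gamma;s,t)-\kappa\int_s^tV_i(\gamma_r)\dd r\right\}.
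\end{equation}
If $\beta>4$, then in addition $h_1>h_2>\cdots$ everywhere on $\HH$.
\end{theorem}

Without the last term, \eqref{eq_main} is \eqref{eq_KPZ}. Thus each interface is a KPZ fixed point which is slowed down by all the others. Taking $i=1$ and $s=0$, we obtain for $\beta>3$
\[
\Bigl(\frac\beta2\Bigr)^{2/3}A_1^\beta\ \overset{d}{=}\ \max_{\gamma(0)=\gamma(1)=0}\Biggl\{\len_1(\gamma;0,1)-\frac{\beta(\beta-2)}4\int_0^1\sum_{j\ge2}\frac{\mathrm dr}{(h_1(\gamma_r)-h_j(\gamma_r))^2}\Biggr\}.
\]
For $2<\beta\le3$ we prove the inequality $\le$ in \eqref{eq_main}, and the opposite inequality for paths avoiding $\mathcal C_{i-1}\cup\mathcal C_i$; see Proposition \ref{prop_two}. At $\beta=2$ the potential disappears and a reflection takes its place, as in Warren's process.

\begin{theorem}\label{thm_two}
For $\beta=2$ the family $(h_i^N,\LL_i^N)_{i\ge1}$ converges in law as $N\to\infty$. The limit is given by $h_1=\LL_1(o;\cdot)$ and, for $i\ge2$,
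\begin{equation}\label{eq_reflect}
h_i(y,t)=\max_{\substack{\gamma(0)=0\\ \gamma(t)=y}}\ \min\Bigl\{\len_i(\gamma;0,t),\ \inf_{0<r\le t}\bigl(h_{i-1}(\gamma_r)+\len_i(\gamma;r,t)\bigr)\Bigr\}.
\end{equation}
\end{theorem}

In this case $h(\cdot,1)$ is the parabolic Airy line ensemble \cite{PS}, \cite{BO}. So \eqref{eq_reflect} expresses this ensemble through independent directed landscapes. A different representation, by disjoint paths in a single landscape, is given in \cite{DZ}.

\begin{corollary}\label{cor_scale}
For each $\beta\ge2$ there is a process $(h_i,\LL_i)_{i\ge1}$ which has all the properties of limit points stated above, and for which the law of $h$ is invariant under $h(x,t)\mapsto c^{-1}h(c^2x,c^3t)$ for all $c>0$.
\end{corollary}

\begin{rmk}
The constants can be checked as $\beta\to\infty$. Then $A_i^\beta$ tends to the $i$th zero $\mathfrak a_i$ of the Airy function, and \eqref{eq_main} formally becomes $\partial_th_i=\frac14(\partial_xh_i)^2-\theta^2V_i$. The functions $h_i=\theta^{2/3}t^{1/3}\mathfrak a_i-x^2/t$ do solve this system, by the classical identity $\sum_{j\ne i}(\mathfrak a_i-\mathfrak a_j)^{-2}=-\mathfrak a_i/3$.
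\end{rmk}

\subsection{Our methods}
We know of no formulas for the joint law of a multilevel Jack dynamics at time-like separated points, and we use none. Our starting point is that, for two Plancherel specializations, each row is \emph{exactly} a longest chain in a thinned Poisson process. Near the edge the rows are at distances of order $N^{1/3}$, so the proportion of rejected points is of order $N^{-2/3}$. Over a time of order $N$ this changes the rows on precisely the scale of their fluctuations. We can therefore use the convergence of longest chains to the directed landscape, due to Dauvergne and Vir\'ag \cite{DV}.

Three difficulties remain. First, the interaction is singular, so two nearby rows might fall behind very quickly. We show that every point is close to a place where the first few rows are well separated, and we control the growth starting from that place. Second, the thinned environment must give the same landscape as the original one. This is deduced from a rigidity property of the directed landscape, Lemma \ref{lem_rigid}. Third, collisions of interfaces could contribute an extra term, as they do for $\beta=2$. We show that for $\beta>3$ the collision set is too small for this.

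\subsection{Further developments and open problems}
For $\beta>2$ we do not prove that the limit point is unique. This would follow from uniqueness in law for the infinite system \eqref{eq_main}.

We expect \eqref{eq_main} to hold for all $\beta>2$. We also expect $h(\cdot,t)$ to be a rescaled Airy$_\beta$ line ensemble minus a parabola; here only its law at each fixed $x$ is identified.

For $\beta<2$ the interaction speeds up the growth, and our upper bounds fail. Finally, the same limit should arise from the diffusions of \cite{GS}. An isolated row of those diffusions is not a last passage model, so an additional universality statement would be needed.

\section{Discrete growth via Jack polynomials}\label{sec_disc}

We call a family of nonnegative random variables \emph{tame} if, for each $m$, their $m$th moments are uniformly bounded once $N$ is large enough. The letter $Z$ denotes a tame variable and may change at each occurrence. If $(Z_n)_{n\ge1}$ is a tame family, then $\sup_nn^{-\delta}Z_n$ is tame for every $\delta>0$. Constants $c,C$ and moment bounds may depend on $\theta$, on small exponents $\delta$ and on fixed row indices $i,k$. They do not depend on the running index $j$.

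\subsection{Preliminaries on Jack polynomials}
Let $\hat J_\lambda$ be the Jack symmetric functions, normalized to be orthonormal for the Jack scalar product, in which the first power sum $\mathsf p_1$ has squared norm $1/\theta$. Let $\mathsf A$ be the operator of multiplication by $\mathsf p_1$, so that $[\mathsf A^*,\mathsf A]=1/\theta$. Put $E_a(\nu,\lambda)=\langle\hat J_\nu,e^{a\mathsf A}\hat J_\lambda\rangle$.

We recall some standard consequences of the Pieri rule and the norm formula; see \cite[Chapter VI, Section 10]{M} and \cite{Ke}. We have
\begin{equation}\label{eq_Pieri}
\mathsf A\hat J_\lambda=\sum_i\sqrt{U_i(\lambda)}\,\hat J_{\lambda+e_i}.
\end{equation}
The Poissonized Jack--Plancherel measure is
\[
\pi_N(\lambda)=e^{-N^2/\theta}E_N(\lambda,\emptyset)^2
=e^{-N^2/\theta}\prod_{\square\in\lambda}\frac{N^2}{(a(\square)+\theta l(\square)+\theta)(a(\square)+\theta l(\square)+1)},
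\]
where $a(\square)$ and $l(\square)$ are the arm and leg lengths. Under $\pi_N$ the size $|\lambda|$ is Poisson with mean $N^2/\theta$. The numbers
\[
r_i^\pm(\lambda)=\lim_{n\to\infty}\Bigl(\frac N{\theta n}\Bigr)^{\pm1}\prod_{j\le n,\,j\ne i}\Bigl(1\pm\frac\theta{\ell_i-\ell_j}\Bigr)
\]
are proportional to Kerov's transition and cotransition probabilities. They vanish unless $\lambda\pm e_i$ is a diagram, and
\begin{equation}\label{eq_balance}
\begin{gathered}
\pi_N(\lambda)\,r_i^+(\lambda)=\pi_N(\lambda+e_i)\,r_i^-(\lambda+e_i),\\
r_i^+(\lambda)\,r_i^-(\lambda+e_i)=U_i(\lambda).
\end{gathered}
\end{equation}

We will use the following result of Guionnet and Huang.

\begin{proposition}[\cite{GH}]\label{prop_GH}
Let $\beta\ge1$, and let $\lambda$ have the law $\pi_N$ conditioned on $|\lambda|=n$. As $n\to\infty$, the variables $\theta^{-5/6}n^{-1/6}(\lambda_i-2\sqrt{\theta n})$, $i\ge1$, converge in finite-dimensional distributions to $A^\beta_i$, $i\ge1$.
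\end{proposition}

\subsection{Dynamics along hyperbolas}
Definition \ref{def_model} makes sense for the following reason. Row $k$ can accept a point only at the end of a chain $p_1<\dots<p_k$ with $p_j\in\Pi_j$. The expected number of such chains in $[0,a]\times[0,b]$ is $(ab)^k/k!^2$. Hence only finitely many points matter in each rectangle, and they can be examined in increasing order of $a+b$.

The law of the model is invariant under the \emph{boosts} $(a,b)\mapsto(ca,b/c)$. Let $\Gamma$ be the hyperbola $ab=N^2$, parametrized by $\xi\mapsto(Ne^{\xi/N},Ne^{-\xi/N})$.

\begin{proposition}\label{prop_slice}
The restriction $\lambda(\xi)$ of the Jack growth model to $\Gamma$ is a stationary reversible Markov chain. Its invariant measure is $\pi_N$, and it jumps from $\lambda$ to $\lambda\pm e_i$ at rate $r_i^\pm(\lambda)$.
\end{proposition}

\begin{proof}
We use the construction of \cite{DF}, \cite{BF}, \cite{GS}. Define a field of diagrams on the grid $\delta\mathbb Z_{\ge0}^2$, empty on the axes, as follows. Given the values $\lambda$ and $\mu$ at the northwest and southeast corners of a cell, choose the value $\nu$ at the northeast corner with probability proportional to $E_\delta(\nu,\lambda)E_\delta(\nu,\mu)$. The commutation relation gives
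\[
\sum_\nu E_\delta(\nu,\lambda)E_\delta(\nu,\mu)=e^{\delta^2/\theta}\sum_{\nu}E_\delta(\lambda,\nu)E_\delta(\mu,\nu).
\]
By induction on the number of cells, the law along a down-right lattice path joining the axes is proportional to the product of $E_\delta$ over its edges. Therefore the value at $(a,b)$ has law $\pi_{\sqrt{ab}}$, and the values along the path form a Markov chain. The probabilities of going from $\lambda$ to $\mu$ in the moves $(a,b)\to(a+s,b)$ and $(a,b)\to(a,b-s)$ are, respectively,
\begin{equation}\label{eq_kernels}
e^{-sb/\theta}E_s(\mu,\lambda)\frac{E_b(\mu,\emptyset)}{E_b(\lambda,\emptyset)}
\qquad\text{and}\qquad
E_s(\lambda,\mu)\frac{E_{b-s}(\mu,\emptyset)}{E_b(\lambda,\emptyset)}.
\end{equation}

Compare this field with the restriction of the growth model to the grid, in a fixed rectangle and as long as all diagrams have size at most $K$. Suppose the three known corners of a cell all equal $\lambda$. By \eqref{eq_Pieri}, in both models $\nu=\lambda+e_i$ with probability $\delta^2U_i(\lambda)$ and $\nu=\lambda$ otherwise, up to an error $O_K(\delta^4)$. There are $O_K(\delta^{-1})$ other cells, and in each of them both models give $\nu=\lambda\cup\mu$ with probability $1-O_K(\delta^2)$. Letting $\delta\to0$ and then $K\to\infty$, we see that \eqref{eq_kernels} also describes the growth model. Expanding \eqref{eq_kernels} to first order in $s$ and using \eqref{eq_balance} gives the rates along $\Gamma$.
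\end{proof}

Let $J_j(T)$ be the number of jumps of $\lambda_j(\xi)$ for $0\le\xi\le T$. The next lemma is proved by the method of Davies \cite{Da}.

\begin{lemma}\label{lem_space}
The following variables, indexed by $j\ge1$ and $T\ge1$, form a tame family:
\[
T^{-1}J_j(T),\qquad T^{-1/2}\max_{|\xi|\le T}|\lambda_j(\xi)-\lambda_j(0)|.
\]
\end{lemma}

\begin{proof}
Let $Q$ be the generator of the chain restricted to $|\lambda|\le K$. Let $Q_s$ be obtained by multiplying the off-diagonal entries $r_j^\pm$ by $e^{\pm s}$. By \eqref{eq_balance} and $U_j\le1$, we have $\pi_N(\lambda)r_j^+(\lambda)\le\sqrt{\pi_N(\lambda)\pi_N(\lambda+e_j)}$. Since $Q\le0$ in $L^2(\pi_N)$,
\[
\langle f,Q_sf\rangle\le2(\cosh s-1)\sum_\lambda\pi_N(\lambda)r_j^+(\lambda)f(\lambda)f(\lambda+e_j)\le2(\cosh s-1)\|f\|^2.
\]
The Feynman--Kac formula and the limit $K\to\infty$ give
\[
\ev e^{s(\lambda_j(T)-\lambda_j(0))}\le e^{2T(\cosh s-1)}.
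\]
Multiplying both rates by $e^s$, $s\ge0$, gives $\ev e^{sJ_j(T)}\le e^{2T(e^s-1)}$ in the same way. Now apply Kolmogorov's chaining at integer times, and use the bound on $J_j$ between them.
\end{proof}

\subsection{Estimates for the Jack--Plancherel measure}
In this subsection $\lambda$ has law $\pi_N$ and $h_j=N^{-1/3}(\ell_j-2N)$. Consider the rational functions
\[
W_k(z)=\lim_{n\to\infty}\frac N{\theta n}\prod_{k<j\le n}\Bigl(1+\frac\theta{z-\ell_j}\Bigr),\qquad Y=W_0.
\]
Partial fractions give
\begin{equation}\label{eq_Y}
Y(z)=\sum_j\frac{\theta r_j^+}{z-\ell_j},\qquad
\frac1{Y(z-\theta)}=\frac zN-\sum_j\frac{\theta r_j^-}{z-\ell_j}.
\end{equation}
The next lemma combines the Nekrasov equation \cite{BGG} with the moment argument of \cite{BMP}.

\begin{lemma}\label{lem_local}
Let $z=2N+N^{1/3}\omega$ with $\Im\omega\ge1$. Put $Y=Y(z)$ and $w=|Y+Y^{-1}-2|^{1/2}$. Then $w\le Z|\omega|^{1/2}N^{-1/3}$. If $|\omega|\le3N^{2/3}$, then also
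\begin{equation}\label{eq_local}
\bigl|Y+Y^{-1}-2-\omega N^{-2/3}\bigr|\le Z|\omega|^{1/2}N^{-2/3}.
\end{equation}
The moment bounds are uniform in $\omega$.
\end{lemma}

\begin{proof}
Put $\eta=\Im z$, $\Theta=(w+w^2)/\eta+\eta^{-2}$, and
\[
\Xi=Y(z)+\frac1{Y(z+1-\theta)}-\frac{z+1}N=\theta\sum_j\Bigl(\frac{r_j^+}{z-\ell_j}-\frac{r_j^-}{z+1-\ell_j}\Bigr).
\]
These variables have finite moments, by \eqref{eq_Y}. Since $w=|Y^{1/2}-Y^{-1/2}|$, we have $|Y^{\pm1}-1|\le w+w^2$. The function $1/Y$ preserves the upper half-plane, so the Schwarz--Pick inequality gives
\begin{equation}\label{eq_Xi}
|Y+Y^{-1}-z/N-\Xi|\le C\Theta+1/N.
\end{equation}

Write $\nabla_jF=F(\lambda+e_j)-F(\lambda)$. Adding a box to row $j$ multiplies $Y(z)$ by $1+\theta/((z-\ell_j-1)(z-\ell_j+\theta))$. Hence
\[
|\nabla_j\Xi|\le C\,\frac{|Y-Y^{-1}|+(|Y|+|Y|^{-1})/\eta}{|z-\ell_j|^2}\le\frac{C\eta\Theta}{|z-\ell_j|^2}.
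\]
In particular $|\nabla_j\Xi|\le C\Theta$, and
\[
\sum_j\frac{\theta r_j^+|\nabla_j\Xi|}{|z-\ell_j|}\le\frac{C\Theta\,|\Im Y|}{\eta}\le C\Theta^2.
\]
By \eqref{eq_balance}, $\ev[\Xi F]=-\ev\sum_j\theta r_j^+\nabla_jF/(z-\ell_j)$. Taking $F=\overline\Xi\,|\Xi|^{2m-2}$, we get
\[
\ev|\Xi|^{2m}\le C_m\,\ev\bigl[(|\Xi|+\Theta)^{2m-2}\Theta^2\bigr],\qquad\text{so}\qquad\|\Xi\|_{2m}\le C_m\|\Theta\|_{2m}.
\]
Together with \eqref{eq_Xi}, this shows that $S=\|w^2\|_{2m}$ satisfies
\[
S\le2|\omega|N^{-2/3}+C_m\bigl((\sqrt S+S)/\eta+\eta^{-2}\bigr).
\]
As $\eta\ge N^{1/3}$, we obtain $S\le C_m|\omega|N^{-2/3}$. Substituting this into the bounds on $\Theta$ and $\Xi$ gives \eqref{eq_local}.
\end{proof}

\begin{proposition}\label{prop_static}
For each fixed $k$ there is a tame $Z$ such that
\begin{enumerate}[(a)]
\item $h_j\le Z-j^{3/5}$ for all $j\ge1$;
\item $|h_k|\le Z$;
\item $W_k(x)\ge(1+ZN^{-1/3})^{-1}$ for all $\ell_{k+1}<x\le\ell_1+N^{1/3}$.
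\end{enumerate}
\end{proposition}

\begin{proof}
Recall from \cite{BDJ} that the size $d$ of a longest Poisson chain in a rectangle of area $S$ satisfies
\begin{equation}\label{eq_BDJ}
\|d-2\sqrt S\|_m\le C_m(1+S)^{1/6}\qquad\text{for all }m.
\end{equation}
Since $\lambda_1$ is at most the size of a longest chain of $\Pi_1$ in $[0,N]^2$, the positive part $h_1^+$ is tame. Next, in the notation of Lemma \ref{lem_local}, $-\arg Y\in(0,\pi)$ is the total angle under which the intervals $[\ell_j-\theta,\ell_j]$ are seen from $z$. Therefore
\begin{equation}\label{eq_angle}
|\arg Y|\asymp N^{-1/3}\sum_j\frac{\Im\omega}{|\omega-h_j|^2},\qquad|\arg Y|\le Cw.
\end{equation}

(a) Take $\omega=\ii M$ with $M$ dyadic. We find a tame $Z_0\ge\max(1,h_1)$ such that $\#\{j:|h_j|\le M\}\le Z_0M^{8/5}$ for all $M\ge1$. Then $h_j<-j^{3/5}$ for $j>Z_0^{25}$, which gives (a).

(b) We always have $h_k\ge-3N^{2/3}$. Take $\omega=-M+\ii$ with $1\le M\le2N^{2/3}$. By \eqref{eq_local}, with probability at least $1-C_mM^{-m}$,
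\[
(|Y|+|Y|^{-1})\cos(\arg Y)\le2-\tfrac12MN^{-2/3}.
\]
On this event $|\arg Y|\ge c\sqrt MN^{-1/3}$, so $\sum_j|\omega-h_j|^{-2}\ge c\sqrt M$ by \eqref{eq_angle}. If $h_k\le-2M$, this sum is at most $k+4\sum_j\min(1,h_j^{-2})$, which is tame by (a). Hence $\pp(h_k\le-2M)\le C_mM^{-m}$ for all $m$.

(c) Let $M=\lceil h_1^+\rceil+1$ and $x_*=2N+MN^{1/3}$. The function $W_k$ is positive and decreasing to the right of $\ell_{k+1}$. By \eqref{eq_Y}, $Y(x_*)\ge|Y(x_*+\ii N^{1/3})|$. Thus
\[
W_k(x)^{-1}\le(1+\theta N^{-1/3})^k\,|Y(x_*+\ii N^{1/3})|^{-1}.
\]
It remains to apply $|Y|^{-1}\le1+w+w^2$ and Lemma \ref{lem_local} for each integer value of the tame variable $M$.
\end{proof}

We need two bounds on the gaps $g_k=\ell_k-\ell_{k+1}$. The first one is at a fixed point, the second one along $\Gamma$.

\begin{lemma}\label{lem_gap}
For fixed $k$ and $\delta>0$, and for $N^{-1/3}\le\eps\le1$, we have $\pp(g_k\le\eps N^{1/3})\le C\eps^{\beta+1-\delta}$.
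\end{lemma}

\begin{proof}
Put $e=e_1+\dots+e_k$. Apply \eqref{eq_balance} $k$ times. The factors involving two of the first $k$ rows cancel, so
\[
\frac{\pi_N(\lambda+e)}{\pi_N(\lambda)}=\prod_{i\le k}W_k(\ell_i)\,W_k(\ell_i+1-\theta).
\]
Let $Z$ be given by Proposition \ref{prop_static}(c) for $W_{k+1}$, and let $1\le M\le\eps^{-1}$. Suppose that $Z(\lambda)\le M$ and $1\le s\le N^{1/3}/M$. Separating the factors for the pair $(k,k+1)$, we get
\[
\frac{\pi_N(\lambda+se)}{\pi_N(\lambda)}\ge c\prod_{u=0}^{s-1}\Bigl(1+\frac\theta{g_k+u}\Bigr)\Bigl(1+\frac\theta{g_k+u+1-\theta}\Bigr)\ge c\Bigl(\frac s{g_k}\Bigr)^{\beta}.
\]
Sum over $s$. The conditional probability of $\lambda$ given its class modulo $\mathbb Ze$ is at most $Cg_k^\beta(MN^{-1/3})^{\beta+1}$. Each class contains at most $\eps N^{1/3}$ diagrams with $g_k\le\eps N^{1/3}$. So the probability in question is at most $C(\eps M)^{\beta+1}+\pp(Z>M)$. Take $M$ to be a small power of $\eps^{-1}$.
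\end{proof}

\begin{lemma}\label{lem_seed}
For fixed $k$ and $1\le T\le N^{2/3}$ there is $\xi\in[0,T]$ such that $g_l(\xi)\ge\sqrt T/Z$ for all $l\le k$.
\end{lemma}

\begin{proof}
Fix $l\le k$. For $i\le l$ put $\rho_i^\pm=\prod_{j\le l,\,j\ne i}(1\pm\theta/(\ell_i-\ell_j))\ge0$. A residue computation gives $\sum_i\rho_i^\pm=l$, and clearly $\rho_l^-\ge1$. Let $W=(1+ZN^{-1/3})^{-1}$ be the lower bound for $W_{l+1}$ from Proposition \ref{prop_static}(c). Then
\[
r_i^+=\rho_i^+W_l(\ell_i)\ge\rho_i^+W,\qquad
r_i^-=\frac{\rho_i^-}{W_{l+1}(\ell_i-\theta)}\Bigl(1-\frac\theta{\ell_i-\ell_{l+1}}\Bigr).
\]
Hence the drift of $\lambda_1+\dots+\lambda_l$ satisfies
\[
\sum_{i\le l}(r_i^+-r_i^-)\ge lW-\frac{l-\theta/g_l}W\ge\frac\theta{g_l}-2lZN^{-1/3}.
\]
The martingale part has quadratic variation $\sum_{i\le l}J_i(T)$. By Lemma \ref{lem_space}, the Burkholder--Davis--Gundy inequality and stationarity,
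\[
\int_0^T\frac{\mathrm d\xi}{g_l(\xi)}\le Z(\sqrt T+TN^{-1/3})\le2Z\sqrt T.
\]
Sum over $l\le k$ and choose $\xi$ minimizing the integrand.
\end{proof}

\section{Tightness}\label{sec_tight}

In this section $N^{-1/3}\le\eps\le1$. An event holds \emph{with overwhelming probability} (w.o.p.) if, for each $m$ and all large $N$, its probability is at least $1-C_m\eps^m$. We use the distance $\varrho((x,s),(y,t))=|x-y|^{1/2}+|t-s|^{1/3}$. Our goal is the following statement.

\begin{proposition}\label{prop_modulus}
Fix a compact $K\subset\HH$, an index $i$ and $\delta>0$. Then
\begin{equation}\label{eq_tail}
\sup_Kh_j^N\le Z-\tfrac12j^{3/5}\qquad\text{for all }j\ge1.
\end{equation}
Moreover, w.o.p.\ $|h_i^N(p)-h_i^N(q)|\le\eps^{1-\delta}$ for all $p,q\in K$ with $\varrho(p,q)\le\eps$.
\end{proposition}

A boost takes any $p\in K$ to a point $(a,b)=(N',N')$ with $N'\asymp N$. It transforms $h^N$ into a bounded multiple of $h^{N'}$ plus an affine function with bounded coefficients. It changes $\varrho+N^{-1/3}$ by a bounded factor. So it is enough to estimate increments starting from $q_0=(0,1)$ and ending in
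\[
B_\eps=\{(x,t)\text{ on or above }\Gamma:\ |x|\le\eps^2,\ t\le1+\eps^3\}.
\]

\subsection{Step 1: Upper bounds}
The following estimate is of a standard type, cf.\ \cite{BSS}.

\begin{lemma}\label{lem_LPP}
There is a tame $Z$ such that, for all $p=(x,s)$ and $q=(y,t)$ with $1\le s\le t\le1+\eps^3$ and $\min(|x|,|y|)\le\eps^2$,
\[
\LL^N_j(p;q)\le Z\eps-c\,(x-y)^2/\eps^3.
\]
\end{lemma}

\begin{proof}
Replacing $N$ by $N\eps^3$ and translating, we may assume that $\eps=1$, $N\ge1$ and $s,t\in[0,1]$. For fixed ordered points with time difference $\tau$ and space difference $u$, \eqref{eq_BDJ} gives
\[
-2u^2/\tau-Z(\tau^{1/3}+N^{-1/3})\le\LL_j^N\le-u^2/\tau+Z(\tau^{1/3}+N^{-1/3}).
\]
For $2^n\le N^{1/3}$ put $p_n=\bigl(4^{-n}\lfloor4^nx\rfloor,\,8^{-n}(\lfloor8^ns\rfloor-2)\bigr)$. We may assume $s<1$. These points increase from $p_0=(l,-2)$, where $l=\lfloor x\rfloor$, and they lie below $p$. For a given $l$ there are at most $C\,32^n$ possible pairs $(p_n,p_{n+1})$. By a union bound, $\LL_j^N(p_n;p_{n+1})\ge-Z_l2^{-n/2}$ for all of them. The step from the last $p_n$ to $p$ costs at most $CN^{-1/3}$, because $d_j\ge0$. By superadditivity, $\LL_j^N((l,-2);p)\ge-Z_l$ uniformly in $p$.

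In the same way $\LL_j^N(q;(l',3))\ge-Z_{l'}$ for $l'=\lfloor y\rfloor$. Using superadditivity once more,
\[
\LL_j^N(p;q)\le\LL_j^N((l,-2);(l',3))+Z_l+Z_{l'}\le Z_{l,l'}-(l-l')^2/5.
\]
One of $l,l'$ is bounded, so $\sup_{l,l'}(Z_{l,l'}-|l-l'|)$ is tame.
\end{proof}

\begin{lemma}\label{lem_upper}
We have $\sup_{B_\eps}h_j^N\le h_j^N(q_0)+Z_j\eps$, where the family $Z_j$ is tame.
\end{lemma}

\begin{proof}
Let $q=(y,t)\in B_\eps$. Join the points of a longest accepted chain for $\lambda_j(q)$ by segments, and let $p=(x,s)$ be the point where this curve crosses $\Gamma$. Then $\lambda_j(q)\le\lambda_j(p)+d_j(p;q)$. Also $s\ge1$, and the parameter of $p$ on $\Gamma$ satisfies $|\xi|\le N^{2/3}|x|$. By Lemma \ref{lem_space} on dyadic scales and Lemma \ref{lem_LPP},
\[
h_j^N(q)-h_j^N(q_0)\le Z(\eps+|x|/\eps)+Z\eps-c\,(x-y)^2/\eps^3.
\]
It remains to maximize over $x$.
\end{proof}

The same proofs work for any bounded $\eps$. After replacing $N$ by a small multiple of $N$, the set $K$ is contained in some $B_C$. Thus \eqref{eq_tail} follows from Lemma \ref{lem_upper} and Proposition \ref{prop_static}(a).

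\subsection{Step 2: Lower bounds}
We prove the second part of Proposition \ref{prop_modulus} by induction on $i$. Assume it for row $i-1$ and all $\delta>0$; for $i=1$ nothing is assumed. Fix a small $\delta>0$. We first consider the case of well separated rows.

\begin{lemma}\label{lem_growth}
Fix $0\le\tau\le\eps^3$ and put $q_1=(0,1+\tau)$. W.o.p.\ the following holds: if $h_l^N(q_0)-h^N_{l+1}(q_0)\ge\eps^{1-4\delta}$ for all $l\le i$, then $h_i^N(q_1)\ge h_i^N(q_0)-\eps^{1-\delta}$.
\end{lemma}

\begin{proof}
Let $B=B_{\eps^{1-\delta}}$. W.o.p.\ the following bounds hold on $B$. By Lemma \ref{lem_upper}, $h_i^N$ and $h_{i+1}^N$ exceed their values at $q_0$ by at most $\eps^{1-2\delta}$. By the induction hypothesis, $h_{i-1}^N\ge h_{i-1}^N(q_0)-\eps^{1-2\delta}$. By \eqref{eq_tail} and Proposition \ref{prop_static}(b), $h_j^N\le\eps^{-\delta}-\frac12j^{3/5}$ for all $j$, and $h_i^N(q_0)\ge-\eps^{-\delta}$.

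Call a point of $B$ \emph{safe} if $h_i^N\ge h_i^N(q_0)-\eps^{1-2\delta}$ there. At a safe point, $|h_i^N-h_j^N|\ge\frac12\eps^{1-4\delta}$ for all $j\ne i$, and $|h_i^N-h_j^N|\ge\frac14j^{3/5}$ for $j\ge C\eps^{-2\delta}$. By \eqref{eq_U}, at such a point and for small $\eps$,
\begin{equation}\label{eq_safe}
1-U_i\le C\sum_{j\ne i}(\ell_i-\ell_j)^{-2}\le CN^{-2/3}\eps^{-2+6\delta}\le\varpi:=\tfrac12N^{-2/3}\eps^{-2}.
\end{equation}

Take a longest chain from $q_0$ to $q_1$ among the points of $\Pi_i$ with marks below $1-\varpi$. By \eqref{eq_BDJ}, its size is at least
\[
2N\tau\sqrt{1-\varpi}-Z\eps N^{1/3}\ge2N\tau-(Z+1)\eps N^{1/3}.
\]
Let $u$ be a point of this chain, and apply Lemma \ref{lem_LPP} to the parts before and after $u$. We obtain two conclusions, uniformly in $u$. First, $u$ is within horizontal distance $Z\eps^2$ of $q_0$, so w.o.p.\ it lies in $B$. Second, the part before $u$ has at least $2N(t_u-1)-Z\eps N^{1/3}$ points, where $t_u$ is the time of $u$.

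Now we argue along the chain, on the event that $Z\le\eps^{-\delta}$ for all the variables $Z$ above. If all the points before $u$ are accepted, then the second conclusion shows that the points just below $u$ are safe. By \eqref{eq_safe}, $u$ is accepted as well. Hence the whole chain is accepted, and the lemma follows.
\end{proof}

Now fix any $q\in B_\eps$. It lies on a hyperbola $\Gamma'=(1+\tau)\Gamma$ with $0\le\tau\le\eps^3$. Put $T=\eps^{2-12\delta}N^{2/3}$, and consider a net of mesh $\eps^2N^{2/3}$ in the part $0\le\xi\le T$ of $\Gamma$. By Lemmas \ref{lem_seed} and \ref{lem_space}, w.o.p.\ there is a point $p$ of the net at which $g_l\ge\eps^{1-4\delta}N^{1/3}$ for all $l\le i$.

By boost invariance and a union bound, Lemma \ref{lem_growth} applies at all points of the net at once. Let $p'\in\Gamma'$ lie on the ray from the origin through $p$. Then w.o.p.
\[
\lambda_i(p')-\lambda_i(p)\ge2N\tau-\eps^{1-\delta}N^{1/3}.
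\]
By Lemma \ref{lem_space} on $\Gamma$ and on $\Gamma'$, both $|\lambda_i(p)-\lambda_i(q_0)|$ and $|\lambda_i(p')-\lambda_i(q)|$ are w.o.p.\ at most $\eps^{1-7\delta}N^{1/3}$. The time of $q$ is $1+\tau+O(\eps^4N^{-2/3})$. Therefore $h_i^N(q)\ge h_i^N(q_0)-\eps^{1-8\delta}$ w.o.p.

Given two points of $K$, take as the base point the one with the smaller value of $ab$. Together with Lemma \ref{lem_upper}, we have shown that $|h_i^N(p)-h_i^N(q)|\le\eps^{1-9\delta}$ w.o.p.\ for each fixed pair with $\varrho(p,q)\le\eps$. Apply this to neighboring points of the grids $4^{-n}\mathbb Z\times8^{-n}\mathbb Z$ for $N^{-1/3}\lesssim2^{-n}\le\eps$, take a union bound, and sum over $n$. This gives the required modulus of continuity on the finest grid. Every other point lies, in the coordinatewise order, between two points of that grid at distance $\varrho\le CN^{-1/3}$, and $\lambda_i$ is monotone. Since $\delta$ was arbitrary, Proposition \ref{prop_modulus} is proved.

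\begin{proof}[Proof of Theorem \ref{thm_tight}]
Dauvergne and Vir\'ag \cite{DV} proved that $\LL_i^N$ converges in law to the directed landscape, uniformly on compact subsets of $\{s<t\}$. Propositions \ref{prop_static}(b) and \ref{prop_modulus} give the tightness of $h_i^N$ and part (b). The independence statements in (a) hold before the limit and are preserved in it.

At the point $(x,t)$ the diagram has law $\pi_{N'}$, where $N'=Nt-N^{1/3}x^2/(2t)+o(1)$. Its size $n$ satisfies $2\sqrt{\theta n}=2N'+O(1)$ in probability. Thus (c) follows from Proposition \ref{prop_GH}.
\end{proof}

\section{Equations for subsequential limits}\label{sec_limit}

We use the following facts about the directed landscape.
\begin{enumerate}[(L1)]
\item It is continuous and has independent increments in time. For $s<r<t$, $\LL(x,s;y,t)=\max_z\{\LL(x,s;z,r)+\LL(z,r;y,t)\}$. Between two fixed points there is almost surely a unique geodesic \cite{DOV}.
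\item There is a random constant $C$ such that for all $u=(x,s;y,s+\tau)$,
\[
\bigl|\LL(u)+(x-y)^2/\tau\bigr|\le C\tau^{1/3}\log^{4/3}\bigl(2(\|u\|+2)/\tau\bigr)\log^{2/3}(\|u\|+2);
\]
see \cite[Corollary 10.7]{DOV}. On bounded sets the right side is $O(\tau^{3/10})$.
\item Almost surely, for each compact set of pairs of endpoints there is $\eps>0$ with the following property: two geodesics with such endpoints, defined on the same time interval and at uniform distance at most $\eps$, must meet \cite{BGH}; see also \cite{DSV}.
\end{enumerate}

At equal times put $\LL_i(p;q)=0$ if $p=q$, and $\LL_i(p;q)=-\infty$ otherwise. Whenever $\LL_i^N\to\LL_i$, we have
\begin{equation}\label{eq_usc}
\limsup_N\LL_i^N(p_N;q_N)\le\LL_i(p;q)\qquad\text{if }p_N\to p,\ q_N\to q.
\end{equation}
Only the case $p=(x,s)$, $q=(y,s)$ needs a proof. With $p'=(x,s-\tau)$ and $q'=(y,s+\tau)$, superadditivity gives
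\[
\LL_i^N(p_N;q_N)\le\LL_i^N(p';q')-\LL_i^N(p';p_N)-\LL_i^N(q_N;q').
\]
Let $N\to\infty$, use (L2), and let $\tau\to0$.

\subsection{Step 1: Thinned landscapes}

\begin{lemma}\label{lem_rigid}
Let $\LL$ and $\LL'$ be directed landscapes such that the pair $(\LL,\LL')$ has independent increments in time. If $|\LL-\LL'|(x,s;y,t)\le v(t-s)$ everywhere for some constant $v$, then $\LL=\LL'$ almost surely.
\end{lemma}

\begin{proof}
Fix two points $p,q$, at times $0$ and $1$, say. Let $\LL^{(r)}$ be the composition of $\LL'$ before time $r$ with $\LL$ after time $r$. It is again a directed landscape. Put $X_r=\LL^{(r)}(p;q)$ and $\Delta_r=X_{r+\delta}-X_r$. Then $|\Delta_r|\le v\delta$, and therefore
\begin{equation}\label{eq_double}
\ev(X_1-X_0)^2=\lim_{\delta\to0}\ \delta^{-2}\int_0^{1-\delta}\!\!\int_0^{1-\delta}\ev[\Delta_s\Delta_r]\dd s\dd r.
\end{equation}

Fix $0<s<r<1$ and a small $\delta$. Given both landscapes outside the time slab $[s,s+\delta]$, the variables $X_s$ and $X_{s+\delta}$ have the same law. Let $\tilde\Delta_r$ be the value of $\Delta_r$ after this slab is resampled. Then $\ev[\Delta_s\tilde\Delta_r]=0$, so
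\[
|\ev[\Delta_s\Delta_r]|\le2v^2\delta^2\,\pp(\Delta_r\ne\tilde\Delta_r).
\]
By \eqref{eq_double} and dominated convergence, it suffices to show that this probability tends to zero.

The variable $\Delta_r-\tilde\Delta_r$ is an alternating sum of four passage times. They correspond to two choices in the slab $[s,s+\delta]$ and two choices in the slab $[r,r+\delta]$. Each of the four environments is a directed landscape which equals $\LL^{(r)}$ outside these slabs. As $\delta\to0$, each converges to $\LL^{(r)}$ in probability. Indeed, any joint limit point consists of two landscapes which agree on $[0,s]$, $[s,r]$ and $[r,1]$, and hence everywhere by (L1). The four geodesics from $p$ to $q$ have a fixed law, so they are tight. They therefore converge uniformly, in probability, to the unique geodesic $\gamma$ of $\LL^{(r)}$.

Fix $s<u_1<u<u_2<r$. On $[u_1,u_2]$ all five paths are geodesics of $\LL'$. By (L3), with probability tending to one each of the four meets $\gamma$ both in $[u_1,u]$ and in $[u,u_2]$. It can then be rerouted through $\gamma_u$ without changing its length. On this event each passage time is the sum of the passage times from $p$ to $\gamma_u$ and from $\gamma_u$ to $q$. The first term depends only on the choice in the first slab, and the second only on the choice in the second slab. So the alternating sum vanishes.
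\end{proof}

For $v\ge0$ define $\LL_i^{N,v}$ in the same way as $\LL_i^N$, but using only the points with marks below $1-vN^{-2/3}$.

\begin{proposition}\label{prop_thin}
The pair $\bigl(\LL_i^N,\ \LL_i^{N,v}+v(t-s)\bigr)$ converges in law to $(\LL_i,\LL_i)$.
\end{proposition}

\begin{proof}
The thinned process is a dilation of a Poisson process of unit intensity, and $2N\sqrt{1-vN^{-2/3}}=2N-vN^{1/3}+o(1)$. Hence the second component also converges to a directed landscape. Let $(\LL,\LL')$ be a joint limit point. It has independent increments, and $\LL'\le\LL+v(t-s)$ since $\LL_i^{N,v}\le\LL_i^N$.

For the other direction, choose a longest chain between two fixed points without looking at the marks. It has $(2+o(1))N(t-s)$ points, and the thinning removes $(2v+o(1))N^{1/3}(t-s)$ of them. So $\LL'\ge\LL-v(t-s)$, and Lemma \ref{lem_rigid} applies.
\end{proof}

\subsection{Step 2: Rates and variational inequalities}
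Fix a limit point. By the Skorokhod representation theorem, along a subsequence we may assume that $h_i^N$ and $\LL_i^{N,v}$ converge almost surely for all $i$ and all rational $v\ge0$. We may assume the same for the variables $Z$ in \eqref{eq_tail}, for a sequence of compact sets exhausting $\HH$. We now argue for a fixed realization.

By \eqref{eq_tail}, $V_i$ is a continuous function with values in $(0,\infty]$, and it is finite off $\mathcal C_{i-1}\cup\mathcal C_i$. Put $\mathcal S_i=\mathcal C_{i-1}\cup\mathcal C_i$ if $\beta>2$. If $\beta=2$, put $\mathcal S_i=\mathcal C_{i-1}$ and interpret $\kappa V_i$ as zero. From \eqref{eq_U} and \eqref{eq_tail} we obtain, for $q_N\to q\in\HH$,
\begin{equation}\label{eq_rates}
\begin{aligned}
\liminf_NN^{2/3}\bigl(1-U_i(\lambda(q_N))\bigr)&\ge\kappa V_i(q),\\
\lim_NN^{2/3}\bigl(1-U_i(\lambda(q_N))\bigr)&=\kappa V_i(q)\qquad\text{if }q\notin\mathcal S_i.
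\end{aligned}
\end{equation}
We abbreviate
\[
I_i(\gamma;s,t)=\len_i(\gamma;s,t)-\int_s^t\kappa V_i(\gamma_r)\dd r.
\]
This quantity is additive in the time interval, and it is at most $\LL_i(\gamma_s;\gamma_t)$.

\begin{proposition}\label{prop_two}
Let $\beta\ge2$. Almost surely, the following holds for every $i$.
\begin{enumerate}[(a)]
\item For every $q\in\HH$ there is a path $\gamma$ from $o$ to $q$ such that
\[
h_i(\gamma_t)-h_i(\gamma_s)\le I_i(\gamma;s,t)
\]
for all $s<t$ in its domain.
\item For all $0\le s<t$ and every path $\gamma$ on $[s,t]$ which avoids $\mathcal S_i$,
\begin{equation}\label{eq_lower}
h_i(\gamma_t)\ge h_i(\gamma_s)+I_i(\gamma;s,t).
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Let $\gamma^N$ be the polygonal path from $o$ to $q$ through a longest accepted chain for $\lambda_i(q)$. For any two points $w\le w'$ on it,
\[
h_i^N(q)\le\LL_i^N(o;w)+\LL_i^N(w;w')+\LL_i^N(w';q).
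\]
The left side is bounded. Take $w=w'$ to be the first point with $|x|=R$. By \eqref{eq_usc} and (L2), the limit superior of the right side tends to $-\infty$ with $R$. So the paths $\gamma^N$ are uniformly bounded. They are also asymptotically equicontinuous, since otherwise the middle term could be made to tend to $-\infty$ by \eqref{eq_usc}. Let $\gamma$ be a subsequential uniform limit.

By optimality, $\lambda_i$ at any point of $\gamma^N$ equals the number of chain points passed so far. Let $0<s<t$, and let $v$ be zero or a positive rational smaller than $\min_{[s,t]}\kappa V_i(\gamma_r)$. By \eqref{eq_rates}, for large $N$ all the chain points between times $s$ and $t$ have marks below $1-vN^{-2/3}$. Proposition \ref{prop_thin} gives
\[
h_i(\gamma_t)-h_i(\gamma_s)\le\LL_i(\gamma_s;\gamma_t)-v(t-s).
\]
For $s=0$ this holds with $v=0$. Sum these inequalities over a partition of $[s,t]$ and refine it. The sum of the terms $\LL_i$ can only decrease under refinement, and the lower Darboux sums of $\kappa V_i$ converge to the integral. This proves (a).

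(b) First let $s>0$, and fix $\alpha>0$. Take a fine partition $(t_k)$ of $[s,t]$ of step $\tau$. Let $\mathcal T_k$ be the set of points within horizontal distance $\tau^{3/5}$ of the segment from $p=\gamma_{t_k}$ to $q=\gamma_{t_{k+1}}$. For small $\tau$, each $\mathcal T_k$ avoids $\mathcal S_i$, and there is a rational $v_k$ with
\[
\max_{\mathcal T_k}\kappa V_i<v_k<\kappa V_i(\gamma_{t_k})+\alpha.
\]
By (L2), if $w$ is on the lateral boundary of $\mathcal T_k$ and $\tau$ is small, then
\[
\LL_i(p;w)+\LL_i(w;q)\le\LL_i(p;q)-4\tau^{1/5}+C\tau^{3/10}<\LL_i(p;q).
\]
By Proposition \ref{prop_thin} and \eqref{eq_usc}, a longest chain for $\LL_i^{N,v_k}(p;q)$ therefore stays in $\mathcal T_k$ for large $N$. By \eqref{eq_rates} all its points are accepted. Hence $h_i(q)-h_i(p)\ge\LL_i(p;q)-v_k\tau$. Sum over $k$ and let $\tau,\alpha\to0$. The case $s=0$ follows from the next lemma.
\end{proof}

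\begin{lemma}\label{lem_zero}
Almost surely, for every path $\gamma$ on $[0,t]$ with $\gamma(0)=0$ the following holds: if \eqref{eq_lower} is valid for all $s\in(0,t)$, then it is valid for $s=0$.
\end{lemma}

\begin{proof}
Apply Proposition \ref{prop_static}(b) and Lemma \ref{lem_space} on the hyperbola $ab=(Ns)^2$, and let $N\to\infty$. For $s\le1$ we get
\[
\ev\sup_{|x|\le s^{1/4}}|h_i(x,s)+x^2/s|\le Cs^{1/8}.
\]
So this supremum tends to zero almost surely along $s=2^{-n}$.

We may assume that $\len_i(\gamma;0,t)>-\infty$. This length is at most $\LL_i(o;\gamma_s)+\LL_i(\gamma_s;\gamma_t)$, so (L2) shows that $\gamma(s)^2/s$ is bounded. Using (L2) again, along $s=2^{-n}$ we have
\[
h_i(\gamma_s)\ge\LL_i(o;\gamma_s)-o(1)\ge I_i(\gamma;0,s)-o(1).
\]
Substitute this into \eqref{eq_lower}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_two}]
For $\beta=2$ all points of $\Pi_1$ are accepted, so $h_1=\LL_1(o;\cdot)$. Let $i\ge2$. The path of Proposition \ref{prop_two}(a) and the bound $h_i\le h_{i-1}$ give the inequality $\le$ in \eqref{eq_reflect}.

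Conversely, let $\gamma$ be any path from $o$ to $(y,t)$. If it avoids $\mathcal C_{i-1}$, then $h_i(y,t)\ge\len_i(\gamma;0,t)$ by \eqref{eq_lower}. Otherwise let $r$ be the last time at which it is in $\mathcal C_{i-1}$. We claim that
\[
h_i(y,t)\ge h_{i-1}(\gamma_r)+\len_i(\gamma;r,t).
\]
This is trivial if $r=t$. If $r<t$, apply \eqref{eq_lower} on $[r',t]$ and let $r'\downarrow r$, using $\len_i(\gamma;r,r')\le C(r'-r)^{3/10}$. This proves \eqref{eq_reflect}. That formula determines all the $h_i$ from the landscapes, so the limit point is unique.
\end{proof}

\subsection{Step 3: Collisions}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Fix $i$, a compact rectangle $K\subset\HH$ and a small $\delta>0$. For $\eps=2^{-n}$, tile a neighborhood of $K$ by $O(\eps^{-5})$ closed boxes of size $\eps^2\times\eps^3$. By Theorem \ref{thm_tight}(b), for small $\eps$ each of $h_1,\dots,h_{i+1}$ oscillates by at most $\eps^{1-\delta}$ on each box. By (L2), $\LL_i\le\eps^{1-\delta}$ for pairs of points in the same box.

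\emph{Mark} a box if $h_l-h_{l+1}<3\eps^{1-\delta}$ at its center for some $l\le i$. Every box which meets $\mathcal S_i$ is marked, so $\mathcal S_i\cap K$ lies in the interior of the union of the marked boxes. Passing to the limit in Lemma \ref{lem_gap}, we see that the number $n_\eps$ of marked boxes satisfies
\[
\ev n_\eps\le C\eps^{-5+(1-\delta)(\beta+1-\delta)}.
\]
If $\beta>4$ and $\delta$ is small, then $n_\eps=0$ eventually, by the Borel--Cantelli lemma. So there are no collisions. If $\beta>3$ and $\delta$ is small, then $\eps^{1-\delta}n_\eps\to0$ almost surely.

Now let $\gamma$ be any path on $[s,t]$ with graph in $K$. Follow it until it first enters a marked box, and cut out the time interval from this moment to its last visit to that box. Continue in the same way with the other marked boxes. At most $n_\eps$ intervals are cut out. The two endpoints of each such interval $[r,r']$ lie in one box, so
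\[
h_i(\gamma_{r'})-h_i(\gamma_r)\ge-\eps^{1-\delta}\ge I_i(\gamma;r,r')-2\eps^{1-\delta}.
\]
On the closure of each remaining interval the path avoids $\mathcal S_i$, and Proposition \ref{prop_two}(b) applies. Adding up,
\[
h_i(\gamma_t)-h_i(\gamma_s)\ge I_i(\gamma;s,t)-2\eps^{1-\delta}n_\eps.
\]
Let $\eps\to0$ and let $K$ exhaust $\HH$. We obtain \eqref{eq_lower} for all paths and all $s>0$. Lemma \ref{lem_zero} extends it to $s=0$. This is the inequality $\ge$ in \eqref{eq_main}. Proposition \ref{prop_two}(a) gives the opposite inequality and shows that the maximum is attained.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_scale}]
The set of limit laws in Theorem \ref{thm_tight} is nonempty and compact. It is preserved by the scaling group, because $h^{c^3N}(x,t)=c^{-1}h^N(c^2x,c^3t)$, and similarly for $\LL^N$. This group is abelian, so by the Markov--Kakutani theorem the set carries an invariant probability measure. The corresponding mixture of limit laws is scale invariant.

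Almost sure properties and prescribed marginals are preserved under mixing. So is the independence in Theorem \ref{thm_tight}(a), since the landscapes after time $t$ have the same law under every limit point.
\end{proof}

\end{document}
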